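\documentclass[leqno,11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\fin{\mathcal O}
\newcommand\Sk{\mathrm{Sk}}
\newcommand\eps{\varepsilon}
\newcommand\mm{\mathfrak m}
\DeclareMathOperator\ot{ot}
\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\upshape\theenumi}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Obs}[Thm]{Observation}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exm}[Thm]{Example}

\title{On exponential integer parts and Skolem's $\eps_0$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Skolem's conjecture of 1956 that the functions built from $1$ and $x$ by addition, multiplication, and
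powering have order type $\eps_0$ under eventual domination. More precisely, the order type of those below a tower of
$n$ twos topped by $x$ is a tower of $n+1$ omegas. We also show that in any integer part closed under powering, of any
exponential field satisfying $\exp t\ge1+t$, the substructure generated by $k$ nonstandard elements has order type
$\eps_i$ for some $i<2k$.
\end{abstract}

\section{Introduction}

Integer parts of ordered fields have been a source of models of weak arithmetic since Shepherdson~\cite{sheph} used
them to describe the models of open induction. Ressayre~\cite{ress} added the requirement that the nonnegative elements
be closed under $2^x$, which leads to exponential integer parts (EIP). Their first-order theory was determined by
Je\v r\'abek~\cite{jer}, while Boughattas and Ressayre~\cite{br} and Kovalyov~\cite{kov} studied EIP closed under the
binary operation $x^y$. We ask what the finitely generated substructures of the latter look like as ordered sets. In the
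absence of exponentiation, $1$ and a nonstandard element generate the nonzero polynomials over $\N$, of order type
$\omega^\omega$. In the presence of $x^y$, already the case of one generator is an old problem of Skolem.

Let $\Sk$ be the least set of functions on the positive reals that contains $1$ and $x$, and with any $f$ and $g$ also
$f+g$, $fg$, and $f^g$. By a theorem of Hardy~\cite{hardy}, these \emph{Skolem functions} are linearly ordered by
eventual domination. Skolem~\cite{skolem} found a subset of order type $\eps_0$, and conjectured that the whole of $\Sk$
is well ordered of type $\eps_0$. Ehrenfeucht~\cite{ehr} deduced from Kruskal's tree theorem that $\Sk$ is well ordered,
and Levitz~\cite{lev} bounded its order type by the least $\alpha$ such that $\eps_\alpha=\alpha$. Subsequent progress
concerned initial segments. Van den Dries and Levitz~\cite{dl} proved that the functions below $2^{2^x}$ have order type
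$\omega^{\omega^\omega}$. Berarducci and Mamino~\cite{bm} proved that the functions below $2^{x^x}$ have order type at
most $\eps_0$; as far as we know, this is the longest segment for which such a bound has been established.

Our main result is a proof of the conjecture, together with the exact position of every exponential tower. Put
\[E_0=x,\qquad E_{n+1}=2^{E_n},\qquad\omega_0=\omega,\qquad\omega_{n+1}=\omega^{\omega_n}.\]
We show in Theorem~\ref{thm:skolem} that \emph{the Skolem functions below $E_n$ have order type $\omega_n$ for every
$n$, and hence $\Sk$ has order type $\eps_0$}. Most of the argument works in an arbitrary EIP closed under powering, as
long as the ambient field satisfies $\exp t\ge1+t$. In this generality, we prove that any $k$ nonstandard elements
generate a substructure whose order type is one of $\eps_0,\dots,\eps_{2k-1}$ (Theorem~\ref{thm:general}). The resulting
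bound $\eps_\omega$ for all finitely generated substructures is optimal.

Like Ehrenfeucht, we use the tree theorem. His argument rests on the fact that if a term $s$ embeds in a term $t$, then
$t-s\ge0$. We keep track of the size of $t-s$, and find that up to a finite factor, it belongs to a fixed well-ordered
monoid $M$. This reduces the problem to counting the archimedean classes of $M$. Counting archimedean classes is also
central to~\cite{bm}. The difficulty is that the class of $f^g$ depends on lower-order terms of $f$, so that a direct
recursion loses an ordinal exponentiation at each of unboundedly many nested powers. We avoid this by bounding the number
of classes in an interval $[a,ad]$ in terms of $d$ alone, uniformly in $a$. Passing from $d$ to $\exp d$ then costs a
single ordinal exponentiation, however deeply the powers are nested.

Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:incr} deals with differences
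of terms, and Section~\ref{sec:classes} with the step from $d$ to $\exp d$. Skolem's conjecture is proved in
Section~\ref{sec:skolem}, and the bound for general integer parts in Section~\ref{sec:general}.
Section~\ref{sec:disc} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

By an \emph{exponential field} we mean an ordered field $R$ with an isomorphism
$\exp\colon\langle R,+,<\rangle\to\langle R_{>0},\cdot,<\rangle$ such that $\exp t\ge1+t$ for all $t$. We write $\ln$
for the inverse of $\exp$, $\exp_n$ for the $n$th iterate of $\exp$, and $a^b=\exp(b\ln a)$. (The exponential
of~\cite{ress,jer} corresponds to our $2^t$; the choice of base has no effect on $a^b$. We will not need $R$ to be
real-closed.) The inequality implies $\exp t\ge(t/n)^n$ for $t\ge0$ and $n\in\N_{>0}$, and
\begin{equation}\label{eq:ln}
\frac{b-a}b\le\ln b-\ln a\le\frac{b-a}a\qquad\text{for }0<a\le b.
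\end{equation}
In particular, $\frac12\le\ln2\le1$. An element $a$ is \emph{finite} if $|a|\le n$ for some $n\in\N$, and
\emph{infinite} otherwise. The ring of finite elements is denoted $\fin$.

An \emph{integer part} of $R$ is a subring $I$ with least positive element $1$ that meets every interval $(a-1,a]$. It
is \emph{closed under powering} if $a^b\in I$ for all positive $a,b\in I$, in which case $I_{\ge0}$ is an EIP. An
example is an ultrapower of $\Z$ inside the corresponding ultrapower of $\R$. Given such an $I$ and a finite nonempty
set $X$ of its positive infinite elements, let $S(X)$ be the closure of $X\cup\{1\}$ under addition, multiplication, and
powering. Distinct elements of $S(X)$ differ by at least $1$, and its finite elements are the positive integers. Treating
finite and infinite $g$ separately, we see that $2^g\ge2g$ for all $g\in S(X)$.

Since $1^g=1$, each element of $S(X)$ is the value of a term over $X\cup\{1\}$ in which the base of every power has value
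at least $2$. By a \emph{term} we always mean a term of this kind. The value of a term is at least as large as the value
of any of its subterms.

For nonnegative elements $a,b$ of an ordered abelian group $G$, we write $a\preceq b$ if $a\le nb$ for some $n\in\N$,
$a\asymp b$ if $a\preceq b\preceq a$, and $a\prec b$ if $b\not\preceq a$. The \emph{archimedean class} of $a>0$ is its
$\asymp$-class $[a]$, and $[A]=\{[a]:a\in A\}$ is linearly ordered by $\preceq$. If $\Gamma$ is a convex subgroup of
$G$, then $A/\Gamma$ denotes the image of $A$ in the ordered group $G/\Gamma$. In an exponential field, these notions
refer to the additive group, and for $a,b>0$ we have $a\asymp b$ iff $\ln a-\ln b\in\fin$.

A quasi-order is a \emph{well-quasi-order} (\emph{wqo}) if every infinite sequence $a_0,a_1,\dots$ has $i<j$ with
$a_i\le a_j$. This property is preserved by subsets, finite unions, finite products, and monotone images. A wqo has a
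finite \emph{basis}, that is, a finite subset such that every element is above one of its members. A linear order is a
wqo iff it is a well-order.

\begin{Thm}[Higman \cite{hig}, Kruskal \cite{kru}]\label{thm:wqo}
\
\begin{enumerate}
\item\label{it:hig} Finite sequences over a wqo form a wqo, where $\vec a\le\vec b$ if there is a strictly increasing
map $\pi$ such that $a_i\le b_{\pi(i)}$ for all $i$.
\item\label{it:kru} Terms built from finitely many constants and binary operations form a wqo under the least relation
$\sqsubseteq$ such that $c\sqsubseteq c$ for each constant $c$, and for each operation $\circ$,
\[s\sqsubseteq t_0\text{ or }s\sqsubseteq t_1\implies s\sqsubseteq t_0\circ t_1,\qquad
s_0\sqsubseteq t_0\text{ and }s_1\sqsubseteq t_1\implies s_0\circ s_1\sqsubseteq t_0\circ t_1.\]
\end{enumerate}
\end{Thm}

By~\ref{it:hig}, a well-ordered set of nonnegative elements of an ordered abelian group generates a well-ordered monoid.

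The order type of a well-ordered set $A$ is denoted $\ot A$. The ordinals $\eps$ with $\omega^\eps=\eps$ are the
\emph{epsilon numbers} $\eps_0<\eps_1<\cdots$, and $\eps_0=\sup_n\omega_n$. We call ordinals of the form
$\omega^{\omega^\eta}$ \emph{principal}. They include all $\omega_n$ and all epsilon numbers, and the ordinals below a
principal ordinal are closed under addition and multiplication. We use three facts without further mention.
\begin{itemize}
\item In a linear order, a finite union of well-ordered subsets of order type less than $\omega^\theta$ has order type
less than $\omega^\theta$ (Carruth~\cite{car}).
\item If $\ot\{a\in A:a\le b\}<\gamma$ for every $b\in A$, then $\ot A\le\gamma$.
\item If $A$ is partitioned into convex pieces of order type at most $\gamma$, and the set of pieces has order type
$\delta$, then $\ot A\le\gamma\cdot\delta$.
\end{itemize}

Finally, Section~\ref{sec:skolem} uses the field $\T$ of logarithmic-exponential series. Its elements are certain formal
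series with real coefficients whose supports are reverse well-ordered subsets of an ordered group of \emph{monomials}.
A series is \emph{purely infinite} if all monomials in its support are greater than $1$. Let $J$ be the set of purely
infinite elements of $\T$, including $0$.

\begin{Thm}[van den Dries, Macintyre, and Marker \cite{dmm1,dmm2}]\label{thm:trans}
$\T$ is an elementary extension of the real exponential field. Each of its elements is uniquely a sum of an element of
$J$, a real, and an infinitesimal element of $\T$. The group of monomials is $\exp J$, and it contains an infinite
element $x$ such that $\ln x$ is also a monomial. For infinitesimal $\eta$, the elements $\exp\eta$ and $\ln(1+\eta)$
are given by their Taylor series.
\end{Thm}

\section{Differences of terms}\label{sec:incr}

We begin with a general way of bounding the order type of a set in terms of the differences of its elements.

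\begin{Def}
Let $U$ be a set of positive elements of an ordered abelian group $G$, and
\[U^*=\{0\}\cup\{\delta\in G:u\le\delta\preceq u\text{ for some }u\in U\}.\]
We write $a\le_Ub$ if $b-a\in U^*$. A set $A\subseteq G$ is \emph{$U$-controlled} if $\le_U$ is a wqo on $A$.
\end{Def}

The set $U^*$ is closed under addition, as a witness $u$ for the larger summand also works for the sum. Thus $\le_U$ is a
partial order contained in $\le$, and controlled sets are well ordered. The following properties are read off the
definition.

\begin{Obs}\label{obs:ctrl}
\
\begin{enumerate}
\item Subsets, translates, finite unions, and sums $A+B$ of $U$-controlled sets are $U$-controlled. A $U$-controlled
set is $U'$-controlled for every $U'\supseteq U$.
\item If $A$ is $U$-controlled, and $|a-b|\in H$ for all $a,b\in A$, where $H$ is an initial segment of $G_{\ge0}$, then
$A$ is $(U\cap H)$-controlled.
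\item If $A$ is $U$-controlled and $\Gamma$ is a convex subgroup, then $A/\Gamma$ is controlled by
$(U\smallsetminus\Gamma)/\Gamma$. The archimedean classes of the latter set are ordered like $[U\smallsetminus\Gamma]$.
\qed
\end{enumerate}
\end{Obs}

\begin{Lem}\label{lem:ctrl}
If $U$ is well ordered, $\beta=\ot[U]$, and $A$ is $U$-controlled, then $\ot A<\omega^{\beta+1}$.
\end{Lem}
\begin{proof}
We use induction on $\beta$. Since $\le_U$ has a finite basis on $A$, it suffices to show that each set
$A_a=\{b\in A:a\le_Ub\}$, $a\in A$, has order type at most $\omega^\beta$. This is clear if $A_a=\{a\}$. Otherwise, it
suffices to show that $\ot(A\cap[a,b])<\omega^\beta$ for every $b\in A_a$ with $b>a$.

Let $u$ be the least element of $U$ such that $u\asymp b-a$, and put $U'=\{v\in U:v<u\}$. Then $\beta'=\ot[U']<\beta$.
Cover $[a,b]$ by finitely many intervals $[a+ju,a+(j+1)u)$. The part of $A$ in each of them is $U'$-controlled, hence its
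order type is less than $\omega^{\beta'+1}\le\omega^\beta$ by the induction hypothesis. The same bound holds for their
union.
\end{proof}

From now on, we fix an exponential field $R$, an integer part $I$ closed under powering, and $S=S(X)$ as in
Section~\ref{sec:prelim}. The set that controls $S$ is suggested by the derivative $gf^{g-1}$ of $f^g$ with respect
to~$f$.

\begin{Def}
$M$ is the multiplicative monoid generated by the elements $f^{g-1}$ for $f,g\in S$, and $f/2$ for $f\in S$, $f\ge2$.
\end{Def}

All elements of $M$ are at least $1$, and taking $g=2$ shows that $S\subseteq M$. The set $M^*$ is closed under
multiplication as well as addition.

\begin{Thm}\label{thm:incr}
$S$ is $M$-controlled, and $M$ is well ordered.
\end{Thm}
\begin{proof}
First note that
\begin{equation}\label{eq:double}
f,g\in S\text{ and }2f\le g\implies f\le_Mg,
\end{equation}
as $g/2\le g-f\le g$. We prove two properties of the operations. In both, $f,f',g\in S$, and bases of powers are at
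least $2$.

The first is that $f\le_Mf\circ g$ and $g\le_Mf\circ g$. For addition, this holds because $S\subseteq M$. For
multiplication and powering, each argument is either equal to the result or at most half of it, so
\eqref{eq:double} applies.

The second is that each operation is $\le_M$-monotone in each argument. Let $0\ne\delta=f'-f\in M^*$. Then
$(f'+g)-(f+g)=\delta$ and $f'g-fg=g\delta$ are in $M^*$. Since $\delta\ge1$, we have $g^{f'}\ge2g^f$, thus
$g^f\le_Mg^{f'}$ by~\eqref{eq:double}. It remains to compare $a=f^g$ with $b=(f')^g$. We may assume $g\ge2$, and in view
of~\eqref{eq:double}, also $b<2a$. Then $f'<2f$. As $\ln b-\ln a=g(\ln f'-\ln f)$, two applications of~\eqref{eq:ln}
give
\[\frac g2f^{g-1}\delta\le\frac{ag\delta}{f'}\le b-a\le\frac{bg\delta}f\le2gf^{g-1}\delta.\]
The left-hand side is in $M^*$ and the right-hand side is four times as large, hence $b-a\in M^*$.

By induction on the definition of $\sqsubseteq$, the two properties imply that the values of any terms $s\sqsubseteq t$
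satisfy $s\le_Mt$. Thus $S$ is $M$-controlled by Theorem~\ref{thm:wqo}~\ref{it:kru}. In particular, $S$ is well ordered.
Since $f^{g-1}$ is nondecreasing in both $f$ and $g$, the generators of $M$ form a well-ordered set of elements $\ge1$,
and consequently $M$ is well ordered.
\end{proof}

We are left with the task of counting archimedean classes of $M$. For the induction to work, we have to count them in
intervals placed arbitrarily far out, and to allow finitely many such intervals to be superimposed.

\begin{Def}\label{def:width}
For $d\ge1$, the \emph{width} $w(d)$ is the least ordinal strictly greater than
\[\ot\{[r\mu]:r\in F,\ \mu\in M,\ 1\preceq r\mu\preceq d\}\]
for every finite set $F$ of quotients of elements of $M$.
\end{Def}

Clearly, $w$ is nondecreasing.

\begin{Cor}\label{cor:segment}
$\ot(S\cap[1,d])<\omega^{w(d)}$ for every $d\ge1$.
\end{Cor}
\begin{proof}
The set is controlled by $U=M\cap[1,d]$, and $\ot[U]<w(d)$. Apply Lemma~\ref{lem:ctrl}.
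\end{proof}

\section{Counting archimedean classes}\label{sec:classes}

Our aim in this section is to bound $w(\exp d)$ in terms of $w(d)$. Taking logarithms turns archimedean classes into
cosets of $\fin$, and elements of $M$ into sums of the following kind.

\begin{Def}
Let
\[C=\{(g-1)h:g,h\in S,\ g\ge2\},\qquad K=\{\mu\ln f:\mu\in M,\ f\in S,\ f\ge2\},\]
and let $\Lambda$ be the additive monoid generated by the elements $c\ln f$ for $c\in C$ and $f\in S$.
\end{Def}

\begin{Lem}\label{lem:basic}
\
\begin{enumerate}
\item\label{it:C} $C$ is an $M$-controlled subset of $M^*$, closed under multiplication by elements of $S$.
\item\label{it:K} $K$ and $\Lambda$ are well ordered, and $\delta\ln f\in K^*$ for all $\delta\in M^*$ and $f\in S$.
\item\label{it:log} The map $[\mu]\mapsto\ln\mu+\fin$ is an order embedding of $[M]$ in $\Lambda/\fin$.
\item\label{it:scales} Every element of $K$ is archimedean equivalent to $\mu$ or to $\mu\ln x$ for some $\mu\in M$ and
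$x\in X$.
\end{enumerate}
\end{Lem}
\begin{proof}
\ref{it:C}: We have $g-1\in M^*$ by~\eqref{eq:double}, thus $C\subseteq M^*$. The identity
\[(g'-1)h'-(g-1)h=(g'-g)h'+(g-1)(h'-h)\]
shows that $C$ is a $\le_M$-monotone image of a subset of $S^2$, so Theorem~\ref{thm:incr} applies.

\ref{it:K}: Both $K$ and the set of generators of $\Lambda$ are monotone images of products of two well-orders, and they
consist of nonnegative elements. The last assertion follows by multiplying $\mu\le\delta\preceq\mu$ by $\ln f$.

\ref{it:log}: Modulo $\fin$, the logarithm of a generator of $M$ is $(g-1)\ln f$ or $\ln f$, and these belong to
$\Lambda$.

\ref{it:scales}: It suffices to prove this for $\ln f$, $f\ge2$, which we do by induction on a term for $f$. The cases
$f\in X$ and $f=2$ are clear. Any other sum or product $f$ has a larger argument $g\ge2$, and then
$\ln g\le\ln f\le2\ln g$. Finally, $\ln(g^h)=h\ln g$.
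\end{proof}

There are three ways to increase a sum $\sum_ic_i\ln f_i$: add a new summand, increase some $c_i$, or increase some
$f_i$. If increases are understood in the sense of $\le_M$, the first two change the sum by elements of $K^*$. The next
lemma says that on scales not represented in $K$, only the third way matters, and it acts almost linearly.

\begin{Lem}\label{lem:lin}
Let $\Gamma\supseteq\fin$ be a convex subgroup of $R$, and $H$ an initial segment of $R_{\ge0}$ such that
$K\cap H\subseteq\Gamma$. Let $A\subseteq\Lambda$ satisfy $|a-b|+\gamma\in H$ for all $a,b\in A$ and
$\gamma\in\Gamma_{\ge0}$. Then there is a finite set $P\subseteq C\times S$ with the following properties.
\begin{enumerate}
\item\label{it:pairs} If $\langle c,f\rangle\in P$, then $f\ge2$, $c\notin\Gamma$, $c\ln2\notin H$, and $c\ln f\le a$ for
some $a\in A$.
\item\label{it:bound} $\ot(A/\Gamma)<\omega^{\ot[U]+1}$, where
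\[U=\Bigl\{\frac c{2f}\mu:\langle c,f\rangle\in P,\ \mu\in M\Bigr\}\cap(H\smallsetminus\Gamma).\]
\end{enumerate}
\end{Lem}
\begin{proof}
The assumption on $H$ implies
\begin{equation}\label{eq:gap}
K^*\cap H\subseteq\Gamma.
\end{equation}
Call a pair $\langle c,f\rangle\in C\times S$ \emph{reduced} if $f\ge2$, and $c\notin\Gamma$ or $f\in X$. We claim that
every $a\in\Lambda$ can be written as
\begin{equation}\label{eq:nf}
a=\gamma+\sum_{i<m}c_i\ln f_i,\qquad\gamma\in\Gamma_{\ge0},\quad\langle c_i,f_i\rangle\text{ reduced}.
\end{equation}
It is enough to treat $a=c\ln f$, by induction on a term for $f$, for all $c\in C$ simultaneously. There is nothing to do
if $f=1$ or $\langle c,f\rangle$ is reduced. Otherwise $c\in\Gamma$, and $f$ is a sum, a product, or a power. If $f=g+h$
with $h\le g$, then $c\ln f-c\ln g$ lies in $[0,c\ln2]\subseteq\Gamma$. In the other two cases, we use
$c\ln(gh)=c\ln g+c\ln h$ and $c\ln(g^h)=(ch)\ln g$. This proves the claim.

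Divide the reduced pairs into finitely many kinds: those with $c\notin\Gamma$, and for each $x\in X$, those with
$c\in\Gamma$ and $f=x$. Put $\langle c,f\rangle\le\langle c',f'\rangle$ if the two pairs are of the same kind,
$c\le_Mc'$, and $f\le_Mf'$. This is a wqo by Theorem~\ref{thm:incr} and Lemma~\ref{lem:basic}~\ref{it:C}. Fix a
representation~\eqref{eq:nf} for each $a\in A$, and quasi-order $A$ by comparing the sequences of pairs as in
Theorem~\ref{thm:wqo}~\ref{it:hig}. Let $A_0$ be a finite basis of this wqo, and let $P$ consist of the pairs
$\langle c,f\rangle$ with $c\notin\Gamma$ that occur in the representations of elements of $A_0$. For such a pair,
$c\ln2\in K^*\smallsetminus\Gamma$, hence $c\ln2\notin H$ by~\eqref{eq:gap}. Thus \ref{it:pairs} holds.

Let $a\in A_0$ be represented as in~\eqref{eq:nf}, and let $a'\in A$ be above $a$ in the wqo. The representation of $a'$
consists of some $\gamma'\in\Gamma_{\ge0}$, pairs $\langle c'_i,f'_i\rangle\ge\langle c_i,f_i\rangle$ for $i<m$, and
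possibly further pairs, whose total contribution we denote by $\sigma$. Then
\[a'-a+\gamma=\gamma'+\sigma+\sum_{i<m}(c'_i-c_i)\ln f'_i+\sum_{i<m}c_i(\ln f'_i-\ln f_i).\]
All summands on the right are nonnegative, and their sum is in $H$, so each of them is in $H$. The elements $\sigma$ and
$(c'_i-c_i)\ln f'_i$ are also in $K^*$, hence they belong to $\Gamma$ by~\eqref{eq:gap}. In the last sum, $f'_i=f_i$
whenever $c_i\in\Gamma$. For the remaining $i$, we have $c_i\ln2\notin H$, which forces $f'_i<2f_i$. Therefore
\begin{equation}\label{eq:sumset}
a'\in a+\sum_{i:\,c_i\notin\Gamma}B_{c_i,f_i}+\Gamma,\qquad\text{where }
B_{c,f}=\{c(\ln g-\ln f):g\in S,\ f\le g<2f\}\cap H.
\end{equation}

If $f\le g\le g'<2f$, then \eqref{eq:ln} gives
\[\frac c{2f}(g'-g)\le c(\ln g'-\ln g)\le\frac cf(g'-g).\]
Since $S$ is $M$-controlled, it follows that $B_{c,f}$ is controlled by $\frac c{2f}M\cap H$. As $A_0$ is finite,
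\eqref{eq:sumset} and Observation~\ref{obs:ctrl} show that $A/\Gamma$ is controlled by $U/\Gamma$. The set $U$ is well
ordered, being contained in finitely many positive multiples of $M$, so \ref{it:bound} follows from
Lemma~\ref{lem:ctrl}.
\end{proof}

We now put the gaps between the classes of $K$ together by transfinite induction.

\begin{Thm}\label{thm:step}
Let $D>0$ be infinite, and let $\xi>w(D)$ be a principal ordinal. There is $\theta<\xi$ such that
\begin{enumerate}
\item\label{it:win} $\ot\bigl((\Lambda\cap[a,a+D])/\fin\bigr)<\omega^\theta$ for every $a\in R$,
\item\label{it:exp} $w(\exp D)\le\omega^\theta$.
\end{enumerate}
In particular, $w(\exp D)<\omega^\xi$.
\end{Thm}
\begin{proof}
Put $\kappa=w(D)$, and $\beta(d)=\ot[K\cap[0,2d]]$ for $1\le d\le D$. Note that $\kappa\ge1$, and $\beta(d)\ge1$ as
$\ln2\in K$. We show by induction on $\beta(d)$ that
\begin{equation}\label{eq:ind}
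\ot\bigl((\Lambda\cap[a,a+d])/\fin\bigr)<\omega^{\kappa\cdot(\beta(d)+1)}\qquad\text{for all }a\in R.
\end{equation}
Let $A=\Lambda\cap[a,a+d]$, let $H=[0,2d]$, and let $\Gamma$ be the convex subgroup generated by $K\cap H$. It includes
$\fin$.

First we count the cosets of $\Gamma$ that meet $A$: we claim that
\begin{equation}\label{eq:cosets}
\ot(A/\Gamma)<\omega^\kappa.
\end{equation}
If $d\in\Gamma$, there is at most one such coset. Otherwise all elements of $\Gamma$ are less than $d$, so
Lemma~\ref{lem:lin} applies. The resulting set $U$ is contained in $[1,2d]$. Moreover, each of the finitely many factors
$c/2f$ is archimedean equivalent to a quotient of elements of $M$, because $c\in M^*$. Thus $\ot[U]<w(d)\le\kappa$, and
\eqref{eq:cosets} follows.

Next, let $B$ be a nonempty intersection of $A$ with a coset of $\Gamma$, and let $b\in B$. Then $b-\min B\preceq u$ for
some $u\in K\cap H$, which we may take to be the least element of $K$ in its archimedean class. If $u$ is finite, then
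$B\cap[\min B,b]$ lies in a single coset of $\fin$. If $u$ is infinite, put $d'=u/3$. Then $1\le d'\le d$, and
$\beta(d')<\beta(d)$ since $2d'<u$. We can cover $[\min B,b]$ by finitely many intervals of length $d'$, and apply the
induction hypothesis to each. In both cases,
\[\ot\bigl((B\cap[\min B,b])/\fin\bigr)<\omega^{\kappa\cdot\beta(d)}.\]
Hence $\ot(B/\fin)\le\omega^{\kappa\cdot\beta(d)}$. Together with~\eqref{eq:cosets}, this gives
\[\ot(A/\fin)\le\omega^{\kappa\cdot\beta(d)}\cdot\ot(A/\Gamma)<\omega^{\kappa\cdot\beta(d)+\kappa},\]
which is~\eqref{eq:ind}.

By Lemma~\ref{lem:basic}~\ref{it:scales}, the set $[K\cap[0,2D]]$ is a union of $|X|+1$ sets, each of which embeds in
$\{[\mu]:\mu\in M,\ \mu\preceq D\}$ and so has order type less than $\kappa$. Thus $\beta(D)<\xi$, and
$\theta=\kappa\cdot(\beta(D)+1)<\xi$ satisfies~\ref{it:win}.

For~\ref{it:exp}, let $r>0$. If $1\preceq r\mu\preceq\exp D$, then the entire coset $\ln\mu+\fin$ lies in
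$[-\ln r-D,-\ln r+2D]$, as $D$ is infinite. This is a union of three intervals of length $D$. By~\ref{it:win} and
Lemma~\ref{lem:basic}~\ref{it:log}, the classes of these elements $r\mu$ have order type less than $\omega^\theta$. The
same is then true of a union of such sets over finitely many $r$.
\end{proof}

\section{Skolem functions}\label{sec:skolem}

The lower bounds come from Skolem's original construction~\cite{skolem}.

\begin{Lem}\label{lem:lower}
Let $x\in X$, and let $A\subseteq S$ have order type $\tau>0$. Then the nonempty finite sums of elements $x^g$, $g\in A$,
form a set of order type $\omega^\tau$. In particular, $\ot S$ is an epsilon number.
\end{Lem}
\begin{proof}
If $g<h$ are in $S$, then $h-g\ge1$, thus $x^g\prec x^h$. Consequently, the sums $x^{g_1}+\dots+x^{g_m}$ with
$g_1\ge\dots\ge g_m$ are compared in the same way as Cantor normal forms of nonzero ordinals below $\omega^\tau$. Taking
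$A=S$ gives $\omega^{\ot S}\le\ot S$.
\end{proof}

For the upper bound, we need a starting point for Theorem~\ref{thm:step}. We obtain it by realizing $\Sk$ in the field
$\T$ of Theorem~\ref{thm:trans}. The next two lemmas adapt the description of Skolem functions as surreal numbers by
Berarducci and Mamino~\cite{bm}.

\begin{Lem}\label{lem:ip}
$\Z+J$ is an integer part of $\T$ closed under powering.
\end{Lem}
\begin{proof}
It is a subring with least positive element $1$, and an integer part by the decomposition in Theorem~\ref{thm:trans}.
Let $f,g\in\Z+J$ be positive. We may assume that $f\ge2$ and $g$ is infinite. Write $f=r\mm(1+\eta)$, where $r$ is a
positive real, $\mm\ge1$ is a monomial, and $\eta$ is infinitesimal. Let $Y$ be the monoid of all monomials that are at
least $\mm^{-j}$ for some $j\in\N$. The support of $\eta$ is contained in $Y$, hence so are the supports of
$\ln f=\ln\mm+\ln r+\ln(1+\eta)$ and of $g\ln f$.

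Write $g\ln f=a+s+\zeta$ with $a\in J$, $s\in\R$, and $\zeta$ infinitesimal. Then $f^g=\exp a\cdot\exp s\cdot\exp\zeta$,
and the support of $\exp\zeta$ is contained in $Y$. The monomial $\exp a\asymp f^g$ is greater than every
$\mm^j\asymp f^j$, because $f^{g-j}$ is infinite. Thus $f^g\in J$.
\end{proof}

In the rest of this section, $R=\T$, $I=\Z+J$, and $X=\{x\}$. For any terms $s,t$, one of the relations $s<t$, $s=t$,
$s>t$ holds for all sufficiently large real arguments~\cite{hardy}, and by elementarity, the same relation holds at
$x\in\T$. Skolem functions are analytic, so those that agree eventually are identical. Thus evaluation at $x$ is an
isomorphism of $\Sk$ onto $S$, and we identify the two.

\begin{Lem}\label{lem:base}
$w(x^k)$ is finite for every $k\in\N$.
\end{Lem}
\begin{proof}
Define groups of monomials $G_0\subseteq G_1\subseteq\cdots$ as follows. Let $G_0=x^\Z$. Given $G_n$, let $T_n$ be the
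ring of elements of $\T$ with support in $G_n$, let $J_n=J\cap T_n$, and put
\[G_{n+1}=x^\Z\cdot\exp(J_n+J_n\ln x).\]
By induction on $n$, every element of $G_n\smallsetminus x^\Z$ lies above or below all of $x^\Z$. Indeed, if this holds
for $n$, then all monomials of a nonzero $a\in J_n+J_n\ln x$ are at least $x$, whence $\ln x\prec x\preceq|a|$.

We claim that $f^g\in T_{n+1}$ whenever $0<f\in T_n$ and $g\in\Z+J_n$. Write $f=r\mm(1+\eta)$ with $r\in\R_{>0}$,
$\mm\in G_n\subseteq G_{n+1}$, and $\eta\in T_n$ infinitesimal. This shows that $\ln f$ belongs to
$T_n+(\Z+J_n)\ln x$, and therefore so does $g\ln f$. That is,
\[g\ln f=j\ln x+(a+b\ln x)+s+\zeta\]
with $j\in\Z$, $a,b\in J_n$, $s\in\R$, and $\zeta\in T_n$ infinitesimal. The claim follows by exponentiating.

Since $S\subseteq\Z+J$, the claim yields $S\subseteq\bigcup_n(\Z+J_n)$ by induction on terms, and then
$M\subseteq\bigcup_nT_n$. Hence every class counted in Definition~\ref{def:width} is the class of a monomial from some
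$G_n$. For $d=x^k$, the only possibilities are $[1],[x],\dots,[x^k]$, thus $w(x^k)\le k+2$.
\end{proof}

\begin{Thm}\label{thm:skolem}
For every $n\in\N$, the set $\{f\in\Sk:f<E_n\}$ has order type $\omega_n$. The set $\Sk$ has order type $\eps_0$.
\end{Thm}
\begin{proof}
Define convex subrings $V_0\subseteq V_1\subseteq\cdots$ of $\T$ by $V_0=\fin$ and
\[V_{n+1}=\{a:|a|\le\exp_n(x^k)\text{ for some }k\in\N\}.\]
For $n\ge1$ and $f\ge1$, we have $f\in V_{n+1}$ iff $\ln f\in V_n$. It follows that $E_n\notin V_n$ for all $n$, and
that for $f,g\in S$,
\begin{equation}\label{eq:levels}
f\in V_{n+1}\text{ and }g\in V_n\implies f^g\in V_{n+1};
\end{equation}
for $n=0$, this holds as $g$ is an integer. In particular, $S\subseteq\bigcup_nV_n$.

Next, every $f\in S$ satisfies $f\in V_n$ or $f\ge E_n$ (cf.~\cite{lev,bm}). For $n=0$, this is because a term either
denotes an integer or contains $x$. For $n+1$, we use induction on terms. If an argument of the outermost operation is at
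least $E_{n+1}$, so is the result. If both arguments are in $V_{n+1}$, then by~\eqref{eq:levels} so is the result, unless
it is a power $f^g$ with $g\notin V_n$. In that case $g\ge E_n$, thus $f^g\ge E_{n+1}$. We conclude that
\[\{f\in S:f<E_n\}=S\cap V_n.\]

The set $S\cap V_0$ has order type $\omega_0$. By Lemma~\ref{lem:lower} and~\eqref{eq:levels}, we have
$\ot(S\cap V_{n+1})\ge\omega^{\ot(S\cap V_n)}$, hence $\ot(S\cap V_n)\ge\omega_n$ for all $n$.

Conversely, fix $k\ge1$. We have $w(x^k)<\omega_0$ by Lemma~\ref{lem:base}. Since each $\omega_n$ is principal,
Theorem~\ref{thm:step} gives $w(\exp_n(x^k))<\omega_n$ by induction on $n$. By Corollary~\ref{cor:segment},
\[\ot\bigl(S\cap[1,\exp_n(x^k)]\bigr)<\omega^{\omega_n}=\omega_{n+1}.\]
As $k$ was arbitrary, $\ot(S\cap V_{n+1})\le\omega_{n+1}$. Finally, $\ot S=\sup_n\omega_n=\eps_0$.
\end{proof}

The comparison of two terms at a nonstandard element of a model of true arithmetic is their eventual comparison on $\N$,
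so we obtain:

\begin{Cor}
In a model of $\mathrm{Th}(\N)$, the closure of $1$ and any nonstandard element under addition, multiplication, and
powering has order type $\eps_0$.\qed
\end{Cor}

\section{Arbitrary exponential integer parts}\label{sec:general}

We return to arbitrary $R$, $I$, and $X$. Lemma~\ref{lem:base} is no longer available: for instance, the quotient of two
generators may be infinite, yet smaller than all their iterated logarithms. Its place is taken by a second application
of Lemma~\ref{lem:lin}, which lets us cross any range of scales free of elements of $K$.

\begin{Lem}\label{lem:cross}
Let $\fin\subseteq\Gamma\subseteq\Delta$ be convex subgroups of $R$ with $K\cap\Delta\subseteq\Gamma$. Let $\eps$ be an
epsilon number, and assume there is $\tau<\eps$ such that $\ot\bigl((\Lambda\cap(a+\Gamma))/\fin\bigr)\le\tau$ for all
$a\in R$. Then $w(d)\le\eps$ for every $d\in\Delta$, $d\ge1$.
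\end{Lem}
\begin{proof}
If $r>0$ and $1\le r\mu\in\Delta$, then $0\le\ln(r\mu)\le r\mu$, thus $\ln\mu\in-\ln r+\Delta$. By
Lemma~\ref{lem:basic}~\ref{it:log}, and since $\fin\subseteq\Delta$, we obtain
\begin{equation}\label{eq:embed}
\ot\{[r\mu]:\mu\in M,\ 1\preceq r\mu\in\Delta\}\le\ot\bigl((\Lambda\cap(-\ln r+\Delta))/\fin\bigr).
\end{equation}
It therefore suffices to show that $\ot(A/\fin)<\eps$ whenever $A$ is a nonempty intersection of $\Lambda$ with a coset
of $\Delta$. We use induction along the well-order $\Lambda/\Delta$.

Apply Lemma~\ref{lem:lin} to $A$ with $H=\Delta_{\ge0}$, obtaining $P$ and $U$. Let $\langle c,f\rangle\in P$ and
$r=c/2f$, and choose $a\in A$ with $c\ln f\le a$. As $c$ is infinite and $f\ge2$,
\[a+\ln r\ge(c-1)\ln f\ge\tfrac12c\ln2,\]
and the right-hand side is not in $\Delta$. Thus the coset $-\ln r+\Delta$ lies strictly below $a+\Delta$. By the
induction hypothesis and~\eqref{eq:embed}, the classes that $\langle c,f\rangle$ contributes to $[U]$ have order type
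less than $\eps$. Since $P$ is finite, $\ot[U]<\eps$, hence $\ot(A/\Gamma)<\omega^{\ot[U]+1}<\eps$. Finally,
$\ot(A/\fin)\le\tau\cdot\ot(A/\Gamma)<\eps$.
\end{proof}

\begin{Thm}\label{thm:general}
Let $I$ be an integer part of an exponential field, closed under powering, and let $X$ be a set of $k\ge1$ positive
infinite elements of $I$. Then $S(X)$ has order type $\eps_i$ for some $i<2k$.
\end{Thm}
\begin{proof}
Let $X=\{x_1<\dots<x_k\}$. Put $W_0=\fin$, and for $1\le j\le k$,
\[W_j=\{a:|a|\le\exp_n(x_j)\text{ for some }n\in\N\}.\]
These are convex subrings closed under $\exp$, hence under powering of elements $\ge1$. In particular, $S\subseteq W_k$.
We prove by induction on $j\ge1$ that
\begin{equation}\label{eq:general}
w(d)<\eps_{2j-1}\qquad\text{for all }d\in W_j,\ d\ge1.
\end{equation}
By Corollary~\ref{cor:segment}, the case $j=k$ gives $\ot S\le\eps_{2k-1}$, and Lemma~\ref{lem:lower} then completes the
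proof.

If $x_j\in W_{j-1}$, then $j>1$ and $W_j=W_{j-1}$, so there is nothing to prove. Otherwise $\ln x_j\notin W_{j-1}$, and
we may consider the convex subgroups
\[\Gamma=W_{j-1}\subseteq\Delta=\{a:|a|\prec\ln x_j\}.\]
Every element of $S$ is in $\Gamma$ or at least $x_j$, depending on the generators that occur in its term. Since
$f^{g-1}\ge\max\{f,g\}$ for $f,g\in S$ with $f,g\ge2$, every element of $M$ is in $\Gamma$ or at least $x_j/2$. Hence
every $u\in K$ satisfies $u\in\Gamma$ or $\ln x_j\preceq u$; that is, $K\cap\Delta\subseteq\Gamma$.

The part of $\Lambda$ in a coset of $\Gamma$ has, modulo $\fin$, order type at most $1$ if $j=1$. If $j>1$, its order
type is at most $\eps_{2j-3}$, by the induction hypothesis and Theorem~\ref{thm:step}~\ref{it:win}. In either case,
Lemma~\ref{lem:cross} gives $w(\ln\ln x_j)\le\eps_{2j-2}$. Repeated use of Theorem~\ref{thm:step} with
$\xi=\eps_{2j-1}=\omega^\xi$ now yields~\eqref{eq:general}.
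\end{proof}

\begin{Exm}\label{exm:optimal}
The order types of finitely generated substructures of a single integer part can be cofinal in $\eps_\omega$. In an
ultrapower of $\Z$ by a nonprincipal ultrafilter on $\N$, choose positive infinite elements $x_1,x_2,\dots$ such that
$x_{j+1}$ exceeds the countable set $S(\{x_1,\dots,x_j\})$. The order types of these sets strictly increase with $j$, and
they are epsilon numbers by Lemma~\ref{lem:lower}. Thus $\ot S(\{x_1,\dots,x_k\})\ge\eps_{k-1}$.
\end{Exm}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:skolem} determines the order type of $\Sk$, but it gives no algorithm for comparing two Skolem
functions. Whether there is one is a separate problem, which we have not solved. Equality of Skolem functions is
decidable (Richardson~\cite{rich}), and under Schanuel's conjecture, so is their order, by the theorem of Macintyre and
Wilkie~\cite{mw} on the real exponential field. Our proof never has to decide whether two leading coefficients cancel: the
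finite bases supplied by the wqo arguments absorb all such coincidences, at the price of being non-effective.

We also do not know the exact position of a general Skolem function. For example, the functions below $2^{x^x}$ have order
type strictly between $\omega_2$ and $\omega_3$ by Theorem~\ref{thm:skolem}, and it would be interesting to compute it.

For $k$ generators, there remains a gap between the bound $\eps_{2k-1}$ of Theorem~\ref{thm:general} and the value
$\eps_{k-1}$ guaranteed by Example~\ref{exm:optimal}. Already for $k=1$, we leave open whether a nonstandard element of an
EIP closed under powering can generate a substructure of order type $\eps_1$. By Theorem~\ref{thm:skolem}, this could only
happen in a field that is not a model of the theory of real exponentiation.

\end{document}
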